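\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Beating and inertial manifolds]{Beating between resonant modes and the non-existence of inertial manifolds for reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the reaction-diffusion system
$$u_t=\Delta u-\nabla W(u),\quad x\in\T^3,\ u\in\R^{14},$$
and we construct a smooth dissipative potential $W$ for which the global attractor lies in no finite dimensional Lipschitz manifold. In particular there is no inertial manifold. The mechanism is an infinite sequence of slow beatings between resonant Fourier modes. On a general closed manifold, we show that all such systems (with $W$ allowed to depend on $x$) have an inertial manifold if and only if the spectrum of the Laplacian has arbitrarily large gaps.

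\medskip
\noindent\textsc{Résumé.} Nous construisons sur $\T^3$ un système de réaction-diffusion de type gradient, à potentiel lisse, dont l'attracteur n'est contenu dans aucune variété lipschitzienne de dimension finie. Le mécanisme est une suite infinie de battements lents entre modes résonants. Sur une variété compacte, un tel exemple existe si et seulement si les écarts entre valeurs propres consécutives du laplacien sont bornés.
\end{abstract}

\maketitle

\section{Introduction}

We are interested in the reaction-diffusion system
\begin{equation}\label{RD}
u_t=\Delta u-\nabla_uW(x,u),\quad x\in M,\ u\in\R^m .
\end{equation}
Here $M$ is either a closed connected Riemannian manifold, or a smooth bounded connected open subset of $\R^d$ with Neumann boundary conditions. The potential $W$ is assumed \emph{admissible}: it is $C^\infty$ and equals $|u|^2/2$ for $|u|$ large. We normalize the volume of $M$ to $1$, we write $\|\cdot\|$ for the $L^2$ norm, and we denote by $0=\lambda_0<\lambda_1<\cdots$ the distinct eigenvalues of $-\Delta$.

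It is classical (see \cite{Zel14}) that \eqref{RD} defines a semiflow on $L^2$ with a compact global attractor $\Ac$. This set is the union of the trajectories which are defined and bounded for all $t\in\R$, and it has finite fractal dimension. One would like to conclude that the long time dynamics is that of an ordinary differential equation. For this purpose Foias, Sell and Temam \cite{FST88} introduced \emph{inertial manifolds}: closed, positively invariant, finite dimensional Lipschitz submanifolds\footnote{We only require that the submanifold, with the $L^2$ distance, be locally bi-Lipschitz to a Euclidean space. This includes Lipschitz graphs and $C^1$ submanifolds.} of $L^2$ which attract bounded sets exponentially. Such a manifold contains $\Ac$. It exists as soon as one gap $\lambda_{n+1}-\lambda_n$ is large enough compared with the Lipschitz constant of the nonlinearity (\cite{FST88}, and \cite{Mik91} for the sharp constant). Thus every system \eqref{RD} has an inertial manifold under the spectral gap condition
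\begin{equation}\label{gap}
\sup_n\,(\lambda_{n+1}-\lambda_n)=+\infty .
\end{equation}
On $\T^d=(\R/2\pi\Z)^d$ this condition holds for $d\le2$ and fails for $d\ge3$.

Mallet-Paret and Sell \cite{MPS88} proved that \emph{scalar} equations on $\T^3$ have inertial manifolds nevertheless. Their method does not extend to general systems. In the negative direction, \emph{normally hyperbolic} inertial manifolds need not exist, for scalar equations in dimension four \cite{MPSS93} and for systems in dimension three \cite{Rom00}. Eden, Kalantarov and Zelik \cite{EKZ13} showed that, when the gaps are bounded, an abstract parabolic equation may have an attractor which lies in no Lipschitz manifold, but their nonlinearity is nonlocal. Kostianko and Zelik \cite{KZ18} then gave a local example without inertial manifold, on the circle, with a nonlinearity involving $\partial_xu$. As far as we know, the question has remained open for reaction-diffusion systems, where the nonlinearity is a pointwise function of $u$ (see the surveys \cite{Zel14,Zel23}). The difficulty is that the examples of \cite{EKZ13,KZ18} push every mode one step up the spectrum in a fixed time, whereas multiplication by a smooth function couples two distant wave vectors only very weakly.

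We overcome this with an idea from Hamiltonian PDEs. Grébert and Villegas-Blas \cite{GV11} observed that a coefficient $\cos2x$ in a nonlinear Schrödinger equation couples the modes $e^{ix}$ and $e^{-ix}$. Since these modes are resonant, they exchange all their energy, however weak the coupling is: its size only determines the period of the beating. In a parabolic system, two modes carried by different components can be made resonant, in the sense that they are damped at the same rate, by a potential which does not depend on $x$. An extremely small coefficient, oscillating at the difference of the two wave vectors, then empties one mode into the other. Repeating this indefinitely leads to our main result.

\begin{theorem}\label{main}
There is an admissible potential $W:\R^{14}\to\R$, independent of $x$, such that on $\T^d$, for every $d\ge3$, the attractor of \eqref{RD} has the following properties.
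\begin{itemize}
\item[(a)] It contains two distinct trajectories $u^+$ and $u^-$ with
$$\|u^+(t)-u^-(t)\|\le Ce^{-t\log t}\quad\text{for }t\ge1 .$$
\item[(b)] For every $N$, it contains $N$ points whose mutual distances all lie in an interval $[\delta,2\delta]$, with $\delta=\delta(N)>0$.
\end{itemize}
Consequently $\Ac$ is contained in no finite dimensional Lipschitz submanifold of $L^2$, and \eqref{RD} has no inertial manifold.
\end{theorem}

The first property concerns the dynamics. By Gronwall's lemma, it prevents any injective Lipschitz map $\Ac\to\R^p$ from sending the trajectories to solutions of a Lipschitz differential equation. The second concerns the geometry: $\Ac$ has infinite Assouad dimension. Note that both occur for a gradient system. The torus is not special, and the spectral gap condition turns out to be necessary on every $M$:

\begin{theorem}\label{general}
If \eqref{gap} fails, there is an admissible $W:M\times\R^8\to\R$ for which (b) holds, and (a) holds with the bound $C_ae^{-at}$ for every $a>0$. Hence all the systems \eqref{RD} on $M$ have an inertial manifold if and only if \eqref{gap} holds.
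\end{theorem}

Several other ingredients have known ancestors. Passing from mode to mode to obtain fast decay is the method of Meshkov \cite{Mes91} for elliptic equations. Rowan \cite{Row25} used slow transfers of this kind to dissipate a passive scalar super-exponentially with a smooth time dependent flow on $\T^4$. The obstructions (a) and (b) are those of \cite{EKZ13}. Our clock is a spiralling gradient trajectory, as in the example of Palis and de Melo \cite{PdM82}, and the idea of prescribing a solution first and fitting a potential to it afterwards is used by Tao \cite{Tao16}.

Section 2 constructs the exchanges of energy for a linear time dependent system. In section 3 we embed this system in an autonomous gradient system and we prove both theorems. Section 4 contains some comments, and shows that $W$ cannot be analytic in Theorem \ref{main}.

\section{The resonant exchange}

We use a slow time $s$ defined by
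$$t=\sinh s .$$
Dots denote derivatives in $t$ and primes derivatives in $s$. The exchanges take place on the intervals
$$I_n=\{n\pi+1\le s\le n\pi+2\},\quad n\ge0 .$$
A smooth function of $(s,x)$ is said to be \emph{rapidly decreasing} if each of its derivatives is $O(|s|^{-r})$ for every $r$, uniformly in $x$. We write $\langle\cdot,\cdot\rangle$ for the pointwise Hermitian product of $\C^2$.

\begin{proposition}\label{lin}
Assume that \eqref{gap} fails. There exist a function $\phi_0$ with $|\phi_0|\equiv1$ and $-\Delta\phi_0=\omega\phi_0$, a smooth $2\pi$-periodic real function $\gamma$, a smooth Hermitian $2\times2$ matrix $V(s,x)$, and a smooth solution $w=(w_1,w_2):\R\times M\to\C^2$ of
\begin{equation}\label{L}
w_t=\Delta w+\omega w+\gamma(s)\,(0,w_2)+V(s,x)w
\end{equation}
such that
\begin{itemize}
\item[(i)] $V$ is rapidly decreasing, and for $s\le1$ we have $V=0$ and $w=(\phi_0,0)$;
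\item[(ii)] for every $a>0$, the function $w$ and each of its derivatives in $(t,x)$ are $O(e^{-at})$ as $t\to+\infty$.
\end{itemize}
When $M=\T^3$ we can require in addition that
\begin{itemize}
\item[(iii)] $\|w(t)\|\le Ce^{-t\log t}$ for $t\ge1$;
\item[(iv)] $|w_2|^2$ and $\langle V'w,w\rangle$ do not depend on $x$, and $\langle(\partial_{x_j}V)w,w\rangle=0$ for $j=1,2,3$.
\end{itemize}
\end{proposition}

\begin{proof}
Under (i), the coefficients of \eqref{L} are bounded together with all their derivatives in $(t,x)$. By parabolic regularity, each derivative of $w$ at time $t$ is then bounded by a constant times $\|w(t-1)\|$. So it suffices to prove (ii) for the $L^2$ norm of $w$.

\medskip
\noindent\emph{The case of $\T^3$.} By Legendre's three-square theorem, there are $k_n\in\Z^3$ with $|k_n|^2=4n+1$ for all $n\ge0$. We take $\phi_0=e^{ik_0\cdot x}$ and $\omega=1$, and we choose $\gamma$ with $|\gamma|\le4$ and $\gamma=4(-1)^n$ on $I_n$. Let
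$$E_n=(e^{ik_n\cdot x},0)\ \text{ for $n$ even},\qquad E_n=(0,e^{ik_n\cdot x})\ \text{ for $n$ odd}.$$
When $V=0$, the mode $E_n$ is damped at the rate $\mu_n=4n$ if $n$ is even, and $\mu_n=4n-\gamma(s)$ if $n$ is odd. Our choices give the resonance relation
\begin{equation}\label{res}
\mu_n=\mu_{n+1}\quad\text{on }I_n .
\end{equation}

Fix a smooth function $\vartheta$ equal to $0$ for $s\le1$ and to $\pi/2$ for $s\ge2$. Put $\vartheta_n(s)=\vartheta(s-n\pi)$ and $\ell_n=k_{n+1}-k_n$. We set $V=0$ outside the intervals $I_n$. On $I_n$, listing first the component which carries $E_n$, we set
\begin{equation}\label{V}
V=\dot\vartheta_n\begin{pmatrix}-\sin2\vartheta_n& e^{-i\ell_n\cdot x}\cos2\vartheta_n\\ e^{i\ell_n\cdot x}\cos2\vartheta_n&\sin2\vartheta_n\end{pmatrix}.
\end{equation}
Since $\dot\vartheta_n=\vartheta_n'/\cosh s$ and $|\ell_n|\le2\sqrt{4n+5}$, the matrix $V$ is smooth and rapidly decreasing.

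On $I_n$, the plane of the functions $pE_n+qE_{n+1}$ is invariant. By \eqref{res}, equation \eqref{L} reduces there to
\begin{equation*}
\left\{\begin{array}{l}
\dot p=-\mu_np+\dot\vartheta_n\,(-p\sin2\vartheta_n+q\cos2\vartheta_n),\\
\dot q=-\mu_nq+\dot\vartheta_n\,(p\cos2\vartheta_n+q\sin2\vartheta_n).
\end{array}\right.
\end{equation*}
This system has the solution
$$(p,q)=\rho\,(\cos\vartheta_n,\sin\vartheta_n),\qquad\dot\rho=-\mu_n\rho .$$
It describes half a period of a beating: $p^2-q^2=\rho^2\cos2\vartheta_n$ goes from $\rho^2$ to $-\rho^2$.

Let $w$ be the solution of \eqref{L} which equals $E_0$ for $s\le1$, and let $\rho=\|w\|$. By induction, $w=\rho(\cos\vartheta_nE_n+\sin\vartheta_nE_{n+1})$ on $I_n$, and $w=\rho E_{n+1}$ between $I_n$ and $I_{n+1}$. For $n\pi+1\le s\le(n+1)\pi+1$ we therefore have
$$-\dot\rho/\rho=\mu_{n+1}\ge4n\ge\tfrac4\pi s-6 .$$
As $s\ge\log t$ and $4/\pi>1$, integration gives (iii), and hence (ii).

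The form $\langle Vw,w\rangle$ involves $x$ explicitly only through the real part of
$$e^{i\ell_n\cdot x}\,\big(pe^{ik_n\cdot x}\big)\,\overline{\big(qe^{ik_{n+1}\cdot x}\big)}=pq ,$$
which is real and independent of $x$. Differentiating $V$ in $x_j$ multiplies this quantity by a purely imaginary number. This proves (iv).

\medskip
\noindent\emph{The general case.} Eigenfunctions now have zeros, so we cannot divide by them as we did in \eqref{V}. We use instead the null controllability of the heat equation (\cite{LR95} for closed manifolds, \cite{FI96} for Neumann conditions): any $L^2$ datum can be driven to $0$, in any positive time, by an $L^2$ source supported in any given non-empty open set. It has the following consequence.

\smallskip
\emph{Claim. Let $\phi$ be a real eigenfunction with eigenvalue $\lambda$, and let $B$ be a small open ball in the interior of $M$. There is a smooth real function $P$ on $\R\times M$, satisfying the boundary conditions, such that $P=\phi$ for $t\le0$, $P=0$ for $t\ge1$, and $(\partial_t-\Delta-\lambda)P$ has compact support in $(0,1)\times B$.}
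\smallskip

To see this, take a ball $B_1\Subset B$. Drive the heat equation to zero during $[\frac13,\frac23]$ with a source supported in $B_1$, and multiply the solution by $e^{\lambda t}$. We obtain a function $\hat P$ which equals $\phi$ for $t\le\frac13$ and $0$ for $t\ge\frac23$. It solves $(\partial_t-\Delta-\lambda)\hat P=0$ outside $[\frac13,\frac23]\times\overline{B_1}$, so it is smooth there. Let $\chi\in C_c^\infty(B)$ be equal to $1$ near $\overline{B_1}$, and let $\beta(t)$ be smooth, equal to $1$ for $t\le\frac13$ and to $0$ for $t\ge\frac23$. Then $P=(1-\chi)\hat P+\chi\beta\phi$ proves the claim.

Now take $\phi_0=1$, $\omega=0$, and a real eigenfunction $\phi_n$ for each $\lambda_n$. Let $L=1+\sup_n(\lambda_{n+1}-\lambda_n)$, and choose $\gamma$ with $|\gamma|\le L$ and $\gamma=(-1)^NL$ on $I_N$. We transfer $\phi_n$ to $\phi_{n+1}$ during an interval $I_{N_n}$, where the integers $N_0<N_1<\cdots$ will be chosen inductively with $N_n\equiv n$ mod $2$. Outside these intervals we set $V=0$.

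Suppose that, after the previous transfers, $w$ is a non-zero multiple of $(\phi_n,0)$ if $n$ is even, and of $(0,\phi_n)$ if $n$ is odd. This remains true as long as $V=0$. Let $N\equiv n$ mod $2$ be large, and translate $t$ so that $I_N$ becomes $[0,T]$; then $T\ge e^{N\pi}$. Call $p$ the occupied component and $q$ the empty one, and divide both by the same suitable exponential function of $t$. Equation \eqref{L} becomes
\begin{equation}\label{pq}
\left\{\begin{array}{l}
p_t=(\Delta+\lambda_n)p+V_{11}p+V_{12}q,\\
q_t=(\Delta+\lambda_{n+1}+g)q+V_{12}p+V_{22}q,
\end{array}\right.
\end{equation}
where $g=L-(\lambda_{n+1}-\lambda_n)\ge1$ and $(p,q)=(\phi_n,0)$ at $t=0$.

Apply the claim to $\phi_n$ in a ball where $\phi_{n+1}\ne0$, and to $\phi_{n+1}$ in a ball where $\phi_n\neq0$. This gives functions $P$ and $\tilde P$, independent of $N$, with sources
$$h=(\partial_t-\Delta-\lambda_n)P,\qquad\tilde h=(\partial_t-\Delta-\lambda_{n+1})\tilde P .$$
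We define
$$p(t)=P(t-T+1),\qquad q(t)=e^{g(t-T/2)}\big(\phi_{n+1}-\tilde P(t)\big).$$
These functions solve \eqref{pq} if we take $V=0$ on $[1,T-1]$ and
\begin{align*}
&V_{12}=-e^{g(t-T/2)}\,\tilde h/p,&&V_{11}=-V_{12}\,q/p,&&V_{22}=0&&\text{on }[0,1],\\
&V_{12}=h(t-T+1)/q,&&V_{22}=-V_{12}\,p/q,&&V_{11}=0&&\text{on }[T-1,T].
\end{align*}
Indeed $p=\phi_n$ on the first interval and $q=e^{g(t-T/2)}\phi_{n+1}$ on the second, so the denominators do not vanish on the supports of the sources. At time $T$ we have $p=0$ and $q$ is a non-zero multiple of $\phi_{n+1}$, which completes the transfer.

Each derivative of $V$ in $(t,x)$ is $O(e^{-T/2})$, with a constant which depends on $n$ but not on $N$. In the variables $(s,x)$ this gives
$$\|V\|_{C^n(I_N\times M)}\le C_n\,e^{nN\pi}\exp\big(-\tfrac12e^{N\pi}\big).$$
We choose $N=N_n$ so large that the right-hand side is at most $e^{-N}$. Then (i) holds.

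Finally $w$ never vanishes identically, and \eqref{L} yields
$$\frac d{dt}\log\|w\|\le-\frac{\|\nabla w\|^2}{\|w\|^2}+L+\sup|V| .$$
Discard the two intervals of unit length in each transfer; they form a set of times of density zero. At all other times after $I_{N_n}$, the components of $w$ are eigenfunctions with eigenvalue at least $\lambda_n$, or zero, so that $\|\nabla w\|^2\ge\lambda_n\|w\|^2$. Hence $t^{-1}\log\|w(t)\|\to-\infty$, which is (ii).
\end{proof}

\section{Dynamical consequences}

From now on we denote by $w^*$ the solution given by Proposition \ref{lin}. To make \eqref{L} autonomous, we add a component $y\in\C$ which plays the role of a clock. It will be constant in $x$ and will move along the spiral
$$Y(s)=R(s)e^{is},\qquad R(s)=2-\tfrac2\pi\arctan s .$$
Let $\e(s)=c/(1+s^2)$, with $c>0$ so small that $2\e(s)$ is less than both $R(s)-R(s+\pi)$ and $R(s-\pi)-R(s)$. Then
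$$(s,\nu)\mapsto y=(R(s)+\nu)e^{is}$$
is a diffeomorphism from $\mathcal T=\{|\nu|<2\e(s)\}$ onto an open subset of the annulus $1<|y|<3$. We use $(s,\nu)$ as coordinates on this subset. The first step is to extend functions from a neighborhood of the spiral to the whole plane.

\begin{lemma}\label{ext}
Let $\Phi(s,\nu,\xi)$ be smooth on $\mathcal T\times X$, where $X=M\times\C^3$. Assume that there are smooth functions $\Phi_\pm(\xi)$ such that each derivative of $\Phi-\Phi_\pm$ is $O(|s|^{-r})$ for every $r$ as $s\to\pm\infty$, locally uniformly in $\xi$. Then there is a smooth function $\tilde\Phi(y,\xi)$ on $\C\times X$ which coincides with $\Phi$ for $|\nu|\le\e(s)/2$.
\end{lemma}

\begin{proof}
Let $\beta(y)$ be smooth, equal to $1$ for $|y|\ge\frac52$ and to $0$ for $|y|\le\frac32$. Set $\Phi^0=\beta\Phi_-+(1-\beta)\Phi_+$. On $\mathcal T$, all the derivatives of $\Phi-\Phi^0$ decay faster than any power of $|s|$. Let $\chi\in C_c^\infty((-1,1))$ be equal to $1$ on $[-\frac12,\frac12]$, and let
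$$\Psi=\chi\big(\nu/\e(s)\big)\,(\Phi-\Phi^0),$$
extended by zero outside the image of $\mathcal T$. This function is smooth away from the circles $|y|=1$ and $|y|=3$.

Locally, $s$ is a branch of $\arg y$ and $\nu=|y|-R(s)$. So the derivatives of $s$ and $\nu$ in $y$ are bounded, and those of $\chi(\nu/\e(s))$ grow at most polynomially in $s$. Since $|s|\to\infty$ when $y$ approaches one of the two circles within the support of $\Psi$, all the derivatives of $\Psi$ tend to zero there. Thus $\Psi$ is smooth, and we take $\tilde\Phi=\Phi^0+\Psi$.
\end{proof}

The unknown is now $u=(y,w,z)\in\C\times\C^2\times\C=\R^8$. We look for a smooth real function $F(x,u)$ such that a prescribed family of functions solves
\begin{equation}\label{F}
u_t=\Delta u+\nabla_uF(x,u).
\end{equation}
All the members of the family have the same clock, and their $w$ components are of the form $aw^*$ with $|a|=1$. The role of $z$ is to record the phase $a$ in an eigenfunction, before $w^*$ starts to decay.

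\medskip
\noindent\emph{The family of solutions.} Let $e_1,e_2,\dots$ be orthonormal eigenfunctions of $-\Delta$, with eigenvalues $\Lambda_1\le\Lambda_2\le\cdots$. On $\T^3$ we take exponentials $e^{ik\cdot x}$. The family is indexed by the pairs $\alpha=(N,j)$ with $1\le j\le N$. Choose pairwise disjoint discs in $\{a\in\C:|a-i|<1/2\}$, centered at points $a_\alpha$ of the unit circle. Let $\chi_\alpha$ be a smooth real function supported in the disc of index $\alpha$ and equal to $1$ near $a_\alpha$. Let $\psi(s)$ be smooth, equal to $0$ for $s\le-1$ and to $1$ for $s\ge0$. For constants $\kappa_\alpha>0$ to be fixed below, we put
$$\zeta_\alpha=\kappa_\alpha\,\psi(s)\,e^{-\Lambda_jt},\qquad f_\alpha=\dot\zeta_\alpha+\Lambda_j\zeta_\alpha ,$$
and we regard both as functions of $s$. Note that $f_\alpha$ is supported in $[-1,0]$. The prescribed solutions are
\begin{equation}\label{fam}
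u^\alpha=\big(Y(s),\,a_\alpha w^*,\,\zeta_\alpha e_j\big),\qquad u^\pm=\big(Y(s),\,\pm w^*,\,0\big).
\end{equation}

\medskip
\noindent\emph{The potential.} The source of $z$ comes from
$$G=\sum_\alpha\chi_\alpha\big(w_1\overline{\phi_0(x)}\big)\,G_\alpha,\qquad
G_\alpha=f_\alpha(s)\Re\big(z\overline{e_j(x)}\big)+|e_j(x)|^2\int_s^0f_\alpha'\,\zeta_\alpha\,ds' .$$
Each $G_\alpha$ vanishes identically for $s\ge0$ and is independent of $s$ for $s\le-1$. The integral is there to ensure that
\begin{equation}\label{dG}
\partial_sG_\alpha=0\quad\text{when }z=\zeta_\alpha e_j .
\end{equation}

We fix the constants as follows. First choose $\eta_N>0$ so small that, whenever $\kappa_{N,1},\dots,\kappa_{N,N}\le\eta_N$, the sum of the $N$ corresponding terms of $G$ has $C^N$ norm at most $2^{-N}$ on $\{|z|\le N\}$, and $|\zeta_{N,j}e_j|\le1$ everywhere. Next, by Proposition \ref{lin} (ii), choose $T_N\ge0$ such that
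\begin{equation}\label{TN}
\|w^*(T_N)\|\le\delta_N:=\eta_Ne^{-\Lambda_NT_N}.
\end{equation}
Finally set $\kappa_{N,j}=\eta_Ne^{-(\Lambda_N-\Lambda_j)T_N}\le\eta_N$. Then $G$ is smooth, and $\zeta_{N,j}=\delta_N$ at time $t=T_N$ for all $j\le N$.

In a gradient system the component $w$ acts back on the clock, through the quantity
$$b(s,x)=\tfrac12\gamma'(s)|w_2^*|^2+\tfrac12\langle V'w^*,w^*\rangle .$$
It is the same for all the functions \eqref{fam}, since it does not change when $w^*$ is multiplied by a phase. It vanishes for $s\le1$. It is rapidly decreasing by Proposition \ref{lin} (ii), because a derivative in $s$ only costs a factor $O(1+|t|)$. We compensate for it, and we drive the clock, with
$$D(s,\nu,x)=\int_0^s\Big(\frac{R^2+R'^2}{\cosh s'}-b(s',x)\Big)ds'+\nu\,\frac{R'(s)}{\cosh s}.$$
The function
$$\Phi=\tfrac12\langle V(s,x)w,w\rangle+G+D$$
satisfies the hypothesis of Lemma \ref{ext}, with $\xi=(x,w,z)$. Let $\tilde\gamma(y)$ be a smooth function equal to $\gamma(\arg y)$ for $|y|\ge1$. We define
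$$F=\tfrac\omega2|w|^2+\tfrac12\tilde\gamma(y)|w_2|^2+\tilde\Phi .$$

\begin{lemma}\label{sol}
The functions \eqref{fam} solve \eqref{F} for all $t\in\R$. When $M=\T^3$, the partial gradient $\nabla_xF$ vanishes along each of them.
\end{lemma}

\begin{proof}
These functions stay on $\nu=0$, so we can compute with $\Phi$ and $\gamma(s)$ in place of $\tilde\Phi$ and $\tilde\gamma$. For $s\ge0$ the function $G$ vanishes with all its derivatives. For $s\le0$ we have $w_1\overline{\phi_0}=a_\alpha$ along $u^\alpha$, so that $G=G_\alpha$ in a neighborhood; along $u^\pm$ we have $w_1\overline{\phi_0}=\pm1$, so that $G=0$ in a neighborhood. In all cases $\nabla_wG=0$, and $\partial_sG=0$ by \eqref{dG}.

The equation for $w$ is therefore \eqref{L}, which $aw^*$ satisfies. The equation for $z$ is $z_t=\Delta z+f_\alpha e_j$ along $u^\alpha$ and $z_t=\Delta z$ along $u^\pm$, and both hold.

Since $y$ does not depend on $x$, its equation reads $\dot y=\nabla_yF$. We test it against the basis $\partial_sy=(R'+iR)e^{is}$, $\partial_\nu y=e^{is}$ of $\R^2$. As $\dot y=Y'(s)/\cosh s$, it is equivalent to
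$$\partial_sF=\frac{R^2+R'^2}{\cosh s},\qquad\partial_\nu F=\frac{R'}{\cosh s}.$$
These two identities hold, because $\partial_sF=b+\partial_sD$ and $\partial_\nu F=\partial_\nu D$ along \eqref{fam}.

On $\T^3$, Proposition \ref{lin} (iv) shows that $D$ does not depend on $x$ and that the term containing $V$ does not contribute to $\nabla_xF$. Lastly $|e_j|\equiv1$, so at $z=\zeta_\alpha e_j$ we get $\nabla_xG_\alpha=f_\alpha\zeta_\alpha\Re(e_j\nabla\overline{e_j})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The functions \eqref{fam} take their values in a fixed ball of $\R^8$. Let $W$ be an admissible potential equal to $-F$ on a larger ball. By Lemma \ref{sol} these functions are bounded solutions of \eqref{RD} for $t\in\R$, so they lie on $\Ac$. We have $\|u^+-u^-\|=2\|w^*\|$, and Proposition \ref{lin} (ii) gives the required form of (a). For $j\ne j'$,
$$\|u^{N,j}(T_N)-u^{N,j'}(T_N)\|^2=2\delta_N^2+|a_{N,j}-a_{N,j'}|^2\,\|w^*(T_N)\|^2 .$$
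By \eqref{TN} this lies between $2\delta_N^2$ and $6\delta_N^2$, which proves (b) with $\delta=\sqrt2\,\delta_N$.

Suppose now that $\Ac$ lies in a Lipschitz submanifold of dimension $p$. Being compact, $\Ac$ is covered by finitely many charts, which are $K$-bi-Lipschitz for some $K$. Compactness also forces $\delta(N)\to0$ in (b). So for large $N$ the $N$ points belong to a single chart. Their images are $\delta/K$-separated and lie in a ball of radius $2K\delta$ in $\R^p$. Comparing volumes gives $N\le(4K^2+1)^p$, which is absurd for large $N$. Hence there is no inertial manifold. The converse implication is the classical theorem recalled before \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $M=\T^3$. To remove the dependence on $x$, we add a component $v\in\C^3$ and we set
$$\hat F(v,u)=\tfrac12|v|^2+\beta(v)\,F(\arg v_1,\arg v_2,\arg v_3,u).$$
Here $\beta$ is smooth, compactly supported in $(\C\setminus\{0\})^3$, and equal to $1$ near the set $|v_1|=|v_2|=|v_3|=1$. The function $v^*=(e^{ix_1},e^{ix_2},e^{ix_3})$ satisfies $\Delta v^*+v^*=0$. Let $u$ be one of the functions \eqref{fam}. At $(v^*,u)$ we have $\nabla_u\hat F=\nabla_uF(x,u)$, and $\nabla_v\hat F=v^*$ because $\nabla_xF=0$ by Lemma \ref{sol}. So $(v^*,u)$ solves \eqref{RD} with $m=14$, for any admissible $W$ which is independent of $x$ and equals $-\hat F$ on a large ball.

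The distances between these solutions are the same as before. Thus (b) and the final assertion follow as above, and (a) follows from Proposition \ref{lin} (iii). For $d>3$ we use the same solutions, regarded as independent of $x_4,\dots,x_d$.
\end{proof}

\section{Generalizations and comments}

\begin{itemize}
\item The phase space $L^2$ can be replaced by $H^r$ for any fixed $r\geq0$. It suffices to normalize the $e_j$ in $H^r$ and to use this norm in \eqref{TN}.

\item Theorem \ref{general} applies for instance to $S^2\times\T^2$, and to any product having $\T^3$ as a factor. On round spheres and on $\T^2$, condition \eqref{gap} holds and inertial manifolds always exist.

\item We have not tried to minimize the number of components. By \cite{MPS88}, one component is not enough on $\T^3$.

\item Our clock is constant in space, so the proof does not cover Dirichlet conditions. It also says nothing about scalar equations on general domains, or about the two dimensional Navier--Stokes equations.

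\item The clock travels an infinite distance. In a gradient system this is unavoidable, and for this reason the potential of Theorem \ref{main} cannot be analytic. The precise statement is the following; its proof combines the \L ojasiewicz--Simon inequality with the Dirichlet quotient method of \cite{AN67}.
\end{itemize}

\begin{proposition}\label{analytic}
Let $M$ be a closed manifold and let $W=W(u)$ be admissible. Assume that $W$ is real analytic near a closed ball containing the values of all the elements of $\Ac$. Then $\Ac$ is contained in a Lipschitz graph over finitely many eigenfunctions of $\Delta$.
\end{proposition}

\begin{proof}
Let $\Ec(u)=\int_M\big(\frac12|\nabla u|^2+W(u)\big)$, so that $\frac d{dt}\Ec=-\|u_t\|^2$ along trajectories. By parabolic regularity, $\Ac$ is compact in $C^3$. Simon's inequality \cite[Theorem 3]{Sim83} states that, for each equilibrium $u_0$, there is $\theta\in(0,\frac12)$ such that
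$$|\Ec(u)-\Ec(u_0)|^{1-\theta}\le\|\Delta u-\nabla W(u)\|$$
in a $C^3$ neighborhood of $u_0$. Cover the set of equilibria by finitely many such neighborhoods, whose centers have energies $c_1,\dots,c_p$. On the rest of $\Ac$ the right-hand side is bounded below. So there are $\theta>0$ and $C$ such that $\min_i|\Ec(u)-c_i|^{1-\theta}\le C\|u_t\|$ on all of $\Ac$. Taking the energy as variable of integration, we get for every trajectory on $\Ac$
$$\int_\R\|u_t\|\,dt\le C\int_{\min_\Ac\Ec}^{\max_\Ac\Ec}\max_i|E-c_i|^{\theta-1}\,dE<\infty .$$
Since $u_t$ solves a heat equation with bounded potential, $\|u_t(t)\|_{L^\infty}\le C\|u_t(t-1)\|$. Hence $\int_\R\|u_t\|_{L^\infty}dt$ is bounded uniformly on $\Ac$.

Let $w=u-\tilde u$ be the difference of two trajectories on $\Ac$, with $w(0)\ne0$; then $w(t)\neq0$ for $t\le0$. We have $w_t=-\mathcal Lw$, where
$$\mathcal L=-\Delta+B,\qquad B=\int_0^1\nabla^2W(\tilde u+\tau w)\,d\tau .$$
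The matrix $B$ is symmetric and bounded, and $\int_\R\|B_t\|_{L^\infty}dt\le K$ with $K$ independent of the two trajectories. The quotient $Q=(\mathcal Lw,w)_{L^2}/\|w\|^2$ satisfies $\frac d{dt}\log\|w\|=-Q$ and
$$\dot Q=\frac{(B_tw,w)_{L^2}}{\|w\|^2}-2\Big(\frac{\|\mathcal Lw\|^2}{\|w\|^2}-Q^2\Big)\le\|B_t\|_{L^\infty}.$$
If $Q(0)>K$, then $Q\ge Q(0)-K>0$ for all $t\le0$, and $\|w\|$ is unbounded as $t\to-\infty$. This is impossible on $\Ac$.

Therefore $\|\nabla(u-\tilde u)\|^2\le K_1\|u-\tilde u\|^2$ for all $u,\tilde u\in\Ac$, with $K_1=K+\sup|\nabla^2W|$. Let $\Pi$ be the spectral projector on the eigenvalues at most $2K_1$. Then $\|(1-\Pi)(u-\tilde u)\|\le\|\Pi(u-\tilde u)\|$. So $\Ac$ is a Lipschitz graph over $\Pi\Ac$, and this graph extends to the whole range of $\Pi$ by Kirszbraun's theorem.
\end{proof}

\begin{thebibliography}{MPSS93}

\bibitem[AN67]{AN67} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967), 207--229.

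\bibitem[EKZ13]{EKZ13} A. Eden, V. Kalantarov and S. Zelik, \emph{Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys \textbf{68} (2013), 199--226.

\bibitem[FI96]{FI96} A. Fursikov and O. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series \textbf{34}, Seoul National University, 1996.

\bibitem[FST88]{FST88} C. Foias, G. Sell and R. Temam, \emph{Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations \textbf{73} (1988), 309--353.

\bibitem[GV11]{GV11} B. Gr\'ebert and C. Villegas-Blas, \emph{On the energy exchange between resonant modes in nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011), 127--134.

\bibitem[KZ18]{KZ18} A. Kostianko and S. Zelik, \emph{Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions}, Commun. Pure Appl. Anal. \textbf{17} (2018), 285--317.

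\bibitem[LR95]{LR95} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations \textbf{20} (1995), 335--356.

\bibitem[Mes91]{Mes91} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Mat. Sb. \textbf{182} (1991), 364--383.

\bibitem[Mik91]{Mik91} M. Miklav\v ci\v c, \emph{A sharp condition for existence of an inertial manifold}, J. Dynam. Differential Equations \textbf{3} (1991), 437--456.

\bibitem[MPS88]{MPS88} J. Mallet-Paret and G. Sell, \emph{Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. \textbf{1} (1988), 805--866.

\bibitem[MPSS93]{MPSS93} J. Mallet-Paret, G. Sell and Z. Shao, \emph{Obstructions to the existence of normally hyperbolic inertial manifolds}, Indiana Univ. Math. J. \textbf{42} (1993), 1027--1055.

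\bibitem[PdM82]{PdM82} J. Palis and W. de Melo, \emph{Geometric theory of dynamical systems}, Springer, New York, 1982.

\bibitem[Rom00]{Rom00} A. V. Romanov, \emph{Three counterexamples in the theory of inertial manifolds}, Math. Notes \textbf{68} (2000), 378--385.

\bibitem[Row25]{Row25} K. Rowan, \emph{Superexponential dissipation enhancement on $\T^d$}, preprint, 2025.

\bibitem[Sim83]{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem[Tao16]{Tao16} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\bibitem[Zel14]{Zel14} S. Zelik, \emph{Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014), 1245--1327.

\bibitem[Zel23]{Zel23} S. Zelik, \emph{Attractors. Then and now}, Russian Math. Surveys \textbf{78} (2023), 635--777.

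\end{thebibliography}

\end{document}
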